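\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Edge universality for the Bergman kernel]{Edge universality and a perimeter formula\\ for the Bergman kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotics of the Bergman kernel at the boundary of the region where the Tian-Yau-Zelditch expansion holds, for an arbitrary smooth Hermitian metric on a big line bundle in any dimension. Where the curvature is positive, this region has locally finite perimeter, and at every point of its reduced boundary the rescaled kernel converges to the error function kernel. The first correction to the equilibrium measure has order $m^{n-1/2}$ and is a universal multiple of the perimeter. No symmetry, analyticity or boundary regularity is assumed.
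\end{abstract}
\maketitle

\section{Introduction}

Let $L$ be a big line bundle on a projective manifold $M$ of dimension $n$, and let $e^{-\phi}$ be a smooth Hermitian metric on $L$. Its curvature form
$$\omega=dd^c\phi=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial\phi$$
may have any signature. Given a smooth volume form $dV$, put $\|S\|^2=\int_M|S|^2e^{-m\phi}dV$ for sections $S$ of $L^m$. In terms of an orthonormal basis $S_1,\dots,S_d$ of $H^0(M,L^m)$, the {\it Bergman kernel} and its density are
$$K_m(x,y)=\sum_jS_j(x)\overline{S_j(y)},\qquad B_m(x)=K_m(x,x)e^{-m\phi(x)}.$$

If $\omega>0$ and $dV=\omega^n/n!$, the work of Tian \cite{Tia}, Zelditch \cite{Zel} and Catlin \cite{Cat} gives
\begin{equation}\label{tyz}
B_m\sim m^n+a_1m^{n-1}+a_2m^{n-2}+\cdots .
\end{equation}
The coefficients are by now well understood. Lu \cite{Lu} computed the first three, Xu \cite{Xu} found a closed formula for all of them as sums over directed graphs, and Alexakis and Hirachi \cite{AH} identified them modulo divergences.

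For a general metric, \eqref{tyz} survives only on a part of $M$. Let $\psi$ be the largest plurisubharmonic (psh) metric on $L$ with $\psi\le\phi$, and put
$$w=\phi-\psi\geq0,\qquad D=\{w=0\}.$$
The closed set $D$ is called the {\it droplet}. Let $\mathbb B_+$ be the augmented base locus of $L$, which is empty when $L$ is ample. Let $M_+$ be the open set of points outside $\mathbb B_+$ at which $\omega>0$.

\begin{theorem}[Berman \cite{Ber}]\label{berman}
On $M\setminus\mathbb B_+$ the function $w$ is locally $C^{1,1}$, and
\begin{equation}\label{ma}
(dd^c\psi)^n=\one_D\,\omega^n .
\end{equation}
The measures $m^{-n}B_m\,dV$ converge weakly to the equilibrium measure $\one_{D\cap M_+}\omega^n/n!$. In the interior of $D\cap M_+$ the Bergman kernel has a complete asymptotic expansion, with the same local coefficients as for a positive metric.
\end{theorem}

Outside $D$ the density $B_m$ is exponentially small. What remains is to describe the transition across $\partial D$. It is expected to follow a universal law, given by the function $\erfc(s)=\frac2{\sqrt\pi}\int_s^\infty e^{-t^2}dt$.

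In dimension one this is the edge universality problem for random normal matrices. The law was found for the Ginibre ensemble by Forrester and Honner \cite{FH}, and Ameur, Kang and Makarov \cite{AKM} derived it under a translation invariance hypothesis. Hedenmalm and Wennman \cite{HW} proved it for a connected droplet whose boundary is a real analytic Jordan curve. Cronvall and Wennman \cite{CW} later gave a more direct proof, which applies to more general droplets.

In higher dimensions, the results known to us rely on symmetry. Pokorny and Singer \cite{PS}, Ross and Singer \cite{RS}, and Zelditch and Zhou \cite{ZZ} treated partial Bergman kernels invariant under a torus or a circle. Molag \cite{Mo1,Mo2} treated polynomial kernels for elliptic, tensorized and rotation invariant weights. One obstacle to a general theorem is the set $\partial D$ itself. For $n=1$ it is the free boundary of the classical obstacle problem, whose regularity theory is available \cite{Caf}. For $n\geq2$ it is the free boundary of a degenerate Monge-Amp\`ere equation, and it can have corners (Example \ref{corner}).

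To state our result we need some terminology. We give $M_+$ the Riemannian metric $\sum\phi_{j\bar k}dz_jd\bar z_k$, whose volume form is $d\vol=\pi^n\omega^n/n!$. Functions $\varrho$ and $b_m$ on $M_+$ are defined by
$$dV=\varrho\,\frac{\omega^n}{n!},\qquad B_m\,dV=m^nb_m\,\frac{\omega^n}{n!}.$$
A point $x\in M_+$ is called {\it regular} if there are holomorphic coordinates centered at $x$, and a holomorphic frame of $L$, such that
\begin{equation}\label{regular}
\phi=|z|^2+O(|z|^3),\qquad \one_{r^{-1}D}\to\one_{\{\Re z_1\le0\}}\ \text{ in }L^1_{\rm loc}(\C^n)\text{ as }r\to0 .
\end{equation}

Recall that $D$ has {\it locally finite perimeter} if the distributional gradient of $\one_D$ is a measure. We write $P$ for the total variation of this measure. By De Giorgi's theorem \cite[Theorem 3.59]{AFP}, $P$ is the $(2n-1)$-dimensional Hausdorff measure on the reduced boundary $\partial^*D$. Moreover every point of $\partial^*D$ is regular, and at such a point the rescalings of $P$ converge weakly to the area measure of $\{\Re z_1=0\}$.

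Our main theorem reads as follows.

\begin{theorem}\label{main}
Let $e^{-\phi}$ be any smooth Hermitian metric on a big line bundle $L$.
\begin{enumerate}
\item[i)] The droplet has locally finite perimeter in $M_+$, so $P$-almost every point is regular. For every compact $E\subset M_+$ and $0<\e<1$, the set $\partial D\cap E$ can be covered by $C_E\,\e^{1-2n}$ balls of radius $\e$.

\item[ii)] Let $x$ be a regular point. In the coordinates and frame of \eqref{regular},
\begin{equation}\label{erfc}
\lim_{m\to\infty}\frac{\varrho(x)}{m^n}K_m\Big(\frac z{\sqrt m},\frac\zeta{\sqrt m}\Big)
=\frac12\erfc\Big(\frac{z_1+\bar\zeta_1}{\sqrt2}\Big)\,e^{z\cdot\bar\zeta}
\end{equation}
locally uniformly on $\C^n\times\C^n$.

\item[iii)] In the weak sense of measures on $M_+$,
\begin{equation}\label{inner}
\sqrt m\,\one_D\,(1-b_m)\,d\vol\longrightarrow\frac{1}{2\sqrt{2\pi}}\,P .
\end{equation}
If $L$ is ample and $\omega>0$ at every point of $D$, then also, weakly on $M$,
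\begin{equation}\label{outer}
m^{\frac12-n}\,\one_{M\setminus D}\,B_m\,dV\longrightarrow\frac{1}{2\sqrt{2\pi}\,\pi^n}\,P .
\end{equation}
\end{enumerate}
\end{theorem}

Part i) shows that $\partial D\cap M_+$ has measure zero. Hence the expansion in Theorem \ref{berman} holds almost everywhere for the equilibrium measure. Part iii) shows that, in the $L^1$ sense, a term of order $m^{n-1/2}$ comes before $a_1$. Under the hypotheses of \eqref{outer} we obtain the exact rate in Berman's theorem (Corollary \ref{rate}):
\begin{equation}\label{tv}
\int_M\Big|B_m\,dV-m^n\one_D\frac{\omega^n}{n!}\Big|=\frac{P(M)}{\sqrt{2\pi}\,\pi^n}\,m^{n-\frac12}+o(m^{n-\frac12}).
\end{equation}
In Section \ref{secex} we deduce the same results for weighted polynomials on $\C^n$, and for partial Bergman kernels along a divisor with no circle action.

We obtain only the leading term at the edge. We do not treat the points where $\omega$ degenerates, and we do not classify the limits at boundary points that are not regular.

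The proof has three steps. A comparison of Monge-Amp\`ere masses bounds the perimeter (Section \ref{secdrop}). A Liouville theorem determines the blow-up of $\psi$ at a regular point (Section \ref{secblow}). The blow-up then determines the limit of the spaces of sections (Section \ref{secfock}). The idea of identifying this limit from growth bounds by a Paley-Wiener argument is due to Cronvall and Wennman \cite{CW} in dimension one. Our construction of sections is a variant of Tian's peak section method \cite{Tia}.

\section{The droplet and its perimeter}\label{secdrop}

The letters $c,C$ denote positive constants that do not depend on $m$ or on small radii, and $d\lambda$ is Lebesgue measure. We use three standard facts about continuous psh functions \cite{BT}.
\begin{itemize}
\item The operator $(dd^c\,\cdot)^n$ is continuous under locally uniform convergence.
\item Mixed Monge-Amp\`ere masses of uniformly bounded psh functions are locally bounded (the Chern-Levine-Nirenberg inequality).
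\item If $u,v$ are psh on a bounded open set $G$ and continuous on $\overline G$, and $(dd^cu)^n=0$, then
\begin{equation}\label{max}
\sup_G(v-u)=\sup_{\partial G}(v-u).
\end{equation}
\end{itemize}

The first lemma is in \cite{Ber}.

\begin{lemma}\label{upper}
Every $S\in H^0(M,L^m)$ satisfies $|S|^2\le Cm^n\|S\|^2e^{m\psi}$ on $M$.
\end{lemma}
\begin{proof}
Near any point, choose a frame in which $\phi=O(|z|^2)$. The mean value inequality on a ball of radius $m^{-1/2}$ gives $|S|^2\le Cm^n\|S\|^2e^{m\phi}$. So $\frac1m\log\big(|S|^2/(Cm^n\|S\|^2)\big)$ is a psh metric below $\phi$, and therefore below $\psi$.
\end{proof}

The next lemma is the analogue of Caffarelli's nondegeneracy lemma \cite{Caf}.

\begin{lemma}\label{porous}
Let $E\subset M_+$ be compact. If $x\in E$ lies in the closure of $M\setminus D$ and $r$ is small, then $B(x,r)$ contains a ball of radius $cr$ disjoint from $D$.
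\end{lemma}
\begin{proof}
After enlarging $E$ slightly, we may assume $w(x)>0$. Work in a chart, and fix $c_0>0$ such that $v=\phi-c_0|z-x|^2$ is psh. By \eqref{ma} we have $(dd^c\psi)^n=0$ on
$$G=\{|z-x|<r/2\}\cap\{w>0\}.$$
The function $v-\psi=w-c_0|z-x|^2$ is positive at $x$ and nonpositive on $D$. By \eqref{max}, there is a point $y$ with $|y-x|=r/2$ and $w(y)>c_0r^2/4$. Since $w$ is $C^{1,1}$ and $w=|\nabla w|=0$ on $D$, it follows that $\dist(y,D)\geq cr$.
\end{proof}

\begin{proposition}\label{mink}
Let $U'\Subset U\Subset M_+$ be concentric coordinate balls. Let $D_\e$ be the set of points at Euclidean distance at most $\e$ from $D$. Then, for small $\e$,
$$\lambda\big((D_\e\setminus D)\cap U'\big)\le C\e .$$
\end{proposition}
\begin{proof}
We construct a psh function, within $O(\e)$ of $\psi$, whose Monge-Amp\`ere measure dominates $\omega^n$ on all of $D_\e$. On $U$ put
$$w_\e(z)=\min_{|h|\le\e}w(z+h),\qquad \psi_\e=\phi-w_\e+A\e|z|^2 .$$
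Then
$$\psi_\e(z)=\max_{|h|\le\e}\big(\psi(z+h)+\phi(z)-\phi(z+h)+A\e|z|^2\big).$$
If $A$ is large in terms of the third derivatives of $\phi$, each function in the maximum is psh. So $\psi_\e$ is continuous and psh. Since $w$ is Lipschitz, $|\psi_\e-\psi|\le C\e$.

The function $w_\e$ is a minimum of functions with uniformly bounded Hessians, so it is semiconcave. Thus it has a second order Taylor expansion almost everywhere, and the Hessians of its mollifications converge almost everywhere to this pointwise Hessian. Since $w_\e=0$ on $D_\e$, the pointwise Hessian vanishes almost everywhere on $D_\e$. Mollifying $\psi_\e$ and applying Fatou's lemma, we get
$$(dd^c\psi_\e)^n\geq\one_{D_\e}\,(\omega+A\e\,dd^c|z|^2)^n\geq\one_{D_\e}\,\omega^n .$$

Take $\chi\in C_0^\infty(U)$ with $\chi\geq0$ and $\chi=1$ on $U'$. By \eqref{ma} and integration by parts,
\begin{align*}
\int_{D_\e\setminus D}\chi\,\omega^n&\le\int\chi\,\big((dd^c\psi_\e)^n-(dd^c\psi)^n\big)\\
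&=\sum_{k=0}^{n-1}\int(\psi_\e-\psi)\,dd^c\chi\wedge(dd^c\psi_\e)^k\wedge(dd^c\psi)^{n-1-k}.
\end{align*}
The last sum is at most $C\e$ by the Chern-Levine-Nirenberg inequality. Since $\omega^n\geq c\,d\lambda$ on $U'$, the proposition follows.
\end{proof}

\section{The blow-up at a regular point}\label{secblow}

From now on we write $z=(z_1,z')$, $\xi=\Re z_1$ and $\xi_+=\max(\xi,0)$. The model for $\psi$ at the edge is
$$\Psi_0=|z|^2-2\xi_+^2 .$$

When a solution of $(dd^c\Psi)^n=0$ is smooth and has a Monge-Amp\`ere foliation, its derivatives $\partial\Psi/\partial z_j$ are holomorphic along the leaves \cite{BK}. No foliation is available here. As a substitute, we linearize the maximum principle \eqref{max} along holomorphic vector fields.

\begin{proposition}\label{liouville}
Let $W$ be a real function on $\C^n$ with globally Lipschitz gradient, vanishing on $\{\xi\le0\}$. Suppose that $\Psi=|z|^2-W$ is psh and that $(dd^c\Psi)^n=0$ on $\{\xi>0\}$. Then $\Psi=\Psi_0$.
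\end{proposition}
\begin{proof}
On $\{\xi\geq0\}$ we have $|W|\le C\xi^2$ and $|\nabla W|\le C\xi$. Put
$$f=\frac{\partial\Psi}{\partial z_1}+z_1=2\xi-\frac{\partial W}{\partial z_1},$$
so that $|f|\le C_0\xi$ there. We will show that $f=0$.

Fix $\alpha\in\mathbb R$ and $\e,\delta>0$, and let $h=e^{\sqrt{-1}\alpha}/(1+z_1)$. For small $t>0$ the function
$$v_t(z)=(1-t\delta)\,\Psi\big(z_1+th(z_1),z'\big)+2t\Re(hz_1)-t\e\xi$$
is psh on $\{\xi>-1\}$. Since $\Psi$ is $C^1$, as $t\to0$ we have, locally uniformly,
$$\frac{v_t-\Psi}{t}\longrightarrow u:=2\Re(hf)-\e\xi-\delta\Psi .$$
Apply \eqref{max} to $v_t$ and $\Psi$ on $G=\{0<\xi<R,\ |z|<R'\}$, and let $t\to0$. This gives $\sup_Gu=\sup_{\partial G}u$.

Note that $|hf|\le C_0$ on $\{\xi\geq0\}$. Take $R\geq2C_0/\e$, and consider the three parts of $\partial G$.
\begin{itemize}
\item Where $\xi=0$, we have $u=-\delta|z|^2\le0$.
\item Where $\xi=R$, we have $u\le\delta W\le C\delta R^2$.
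\item Where $|z|=R'$, we have $u\le2C_0-\delta(R'^2-CR^2)$, which is negative for large $R'$.
\end{itemize}
Hence $u\le C\delta R^2$ on the whole strip $0<\xi<R$. Letting $\delta\to0$, then $R\to\infty$, then $\e\to0$, we find $\Re(hf)\le0$ on $\{\xi>0\}$. As $\alpha$ is arbitrary, $f=0$. Its real part gives $\partial W/\partial\xi=4\xi$, so $W=2\xi_+^2$.
\end{proof}

\begin{corollary}\label{blowup}
At a regular point, $r^{-2}\psi(rz)\to\Psi_0$ locally uniformly as $r\to0$. For small $r$, any given compact subset of $\{\xi<0\}$ is contained in $r^{-1}D$, and any given compact subset of $\{\xi>0\}$ is disjoint from $r^{-1}D$.
\end{corollary}
\begin{proof}
A regular point belongs to $D$, so $w$ and $\nabla w$ vanish there. The functions $r^{-2}w(rz)$ therefore form a precompact family in $C^1_{\rm loc}$, and every limit $W$ has globally Lipschitz gradient. By \eqref{regular}, $W=0$ on $\{\xi\le0\}$.

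The function $\Psi=|z|^2-W$ is a locally uniform limit of the psh functions $r^{-2}\psi(rz)$. By \eqref{ma} and \eqref{regular}, it satisfies $(dd^c\Psi)^n=0$ on $\{\xi>0\}$. Proposition \ref{liouville} gives $\Psi=\Psi_0$, which proves the first assertion.

The assertion about $\{\xi>0\}$ follows because $W>0$ there. The assertion about $\{\xi<0\}$ follows from \eqref{regular} and Lemma \ref{porous}.
\end{proof}

\section{The local Bergman kernel and the Fock space}\label{secfock}

Let $\mathcal F$ be the Hilbert space of entire functions on $\C^n$ with the norm
$$\|F\|^2=\pi^{-n}\int|F|^2e^{-|z|^2}d\lambda .$$
For $n=1$, write $F=e^{-z_1^2/2}G$. Then $|F|^2e^{-|z_1|^2}=|G|^2e^{-2\xi^2}$, and Plancherel's theorem gives the Bargmann representation
\begin{equation}\label{barg}
G(z_1)=\int_{\mathbb R}e^{tz_1}g(t)\,dt,\qquad\|F\|^2=\sqrt{2\pi}\int_{\mathbb R}|g(t)|^2e^{t^2/2}dt .
\end{equation}

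For general $n$, let $\mathcal E$ be the linear span of the functions $e^{-z_1^2/2}G(z_1)q(z')$, where $q$ is a polynomial and $G$ is given by \eqref{barg} with $g\in C_0^\infty(-\infty,0)$. Let $\mathcal F_-$ be the closure of $\mathcal E$ in $\mathcal F$.

\begin{lemma}\label{fock}
\begin{enumerate}
\item[i)] The reproducing kernel of $\mathcal F_-$ is the right-hand side of \eqref{erfc}.
\item[ii)] If $F\in\mathcal F$ and $|F|^2\le Ce^{\Psi_0}$, then $F\in\mathcal F_-$.
\item[iii)] If $F\in\mathcal E$, then $|F|^2e^{-\Psi_0}\le C_N(1+|z|)^{-N}$ for every $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
i) By \eqref{barg}, the kernel is
$$e^{z'\cdot\bar\zeta'}\,e^{-(z_1^2+\bar\zeta_1^2)/2}\,\frac1{\sqrt{2\pi}}\int_{-\infty}^0e^{t(z_1+\bar\zeta_1)-t^2/2}dt .$$
Completing the square gives the stated formula.

ii) Expand $F$ in powers of $z'$. By the Cauchy estimates, we may assume $n=1$. The hypothesis then implies that $G$ is bounded on $\{\xi\geq0\}$. The restriction of $G$ to the line $\Re z_1=\xi$ is the Fourier transform of $e^{t\xi}g(t)$. So for $\theta\in C_0^\infty(0,\infty)$ and $\xi\geq0$,
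$$\Big|\int g\theta\,dt\Big|=\Big|\int(e^{t\xi}g)(e^{-t\xi}\theta)\,dt\Big|\le C\,\big\|\widehat{e^{-t\xi}\theta}\big\|_{L^1}.$$
The right-hand side tends to $0$ as $\xi\to\infty$. Hence $g=0$ on $(0,\infty)$.

iii) Suppose $g$ is supported in $[-A,0)$. Integration by parts gives
$$|G|\le C_N(1+|z_1|)^{-N}e^{A\max(-\xi,0)}.$$
It remains to note that $|F|^2e^{-\Psi_0}=|G|^2e^{-2\min(\xi,0)^2}|q|^2e^{-|z'|^2}$.
\end{proof}

Holomorphic sections will be produced by the following form of the $L^2$ estimate.

\begin{lemma}\label{hormander}
Let $E\subset M_+$ be compact. There are $m_0$ and $C$ with the following property. Let $m>m_0$, and let $\sigma$ be a smooth section of $L^m$ supported in $E$. Let $\chi$ be a psh metric on $L^{m-m_0}$ such that $\chi\le(m-m_0)\phi+A$ on $M$, and $dd^c\chi\geq\Lambda\omega$ near the support of $\bar\partial\sigma$, where $\Lambda>0$. Then there is $S\in H^0(M,L^m)$ with
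$$\|S-\sigma\|^2\le\frac{Ce^A}{\Lambda}\int_M|\bar\partial\sigma|^2e^{-\chi-m_0\phi}\,dV .$$
\end{lemma}
\begin{proof}
By the definition of $\mathbb B_+$, for some $m_0$ the bundle $L^{m_0}\otimes K_M^{-1}$ has a singular metric $\phi_0$ that is smooth near $E$ and whose curvature dominates a K\"ahler form. It is bounded above by any smooth metric, up to a constant.

View $\bar\partial\sigma$ as an $(n,1)$-form with values in $L^m\otimes K_M^{-1}$. The H\"ormander-Demailly theorem \cite{Dem}, for the weight $\chi+\phi_0$, gives a solution of $\bar\partial u=\bar\partial\sigma$ with
$$\int|u|^2e^{-\chi-\phi_0}\le\frac C\Lambda\int|\bar\partial\sigma|^2e^{-\chi-m_0\phi}dV.$$
The upper bounds for $\chi$ and $\phi_0$ give $\|u\|^2\le Ce^A\int|u|^2e^{-\chi-\phi_0}$. Take $S=\sigma-u$.
\end{proof}

Fix a smooth function $0\le\kappa\le1$ on $\C^n$ that equals $1$ on $\{|z|\le1\}$ and is supported in $\{|z|<2\}$. Let $x$ be a regular point, and rescale $dV$ so that $\varrho(x)=1$. For a section $S$ of $L^m$, put
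$$\widetilde S(z)=m^{-n/2}S(z/\sqrt m).$$
For each fixed $R$ we then have
\begin{equation}\label{scale}
\int_{|z|<R/\sqrt m}|S|^2e^{-m\phi}dV=(1+o(1))\,\pi^{-n}\int_{|z|<R}|\widetilde S|^2e^{-|z|^2}d\lambda .
\end{equation}

\begin{proposition}\label{approx}
Let $F\in\mathcal E$ and $R\geq1$. Let $\sigma_m$ be the smooth section of $L^m$, supported near $x$, with $\widetilde\sigma_m=\kappa(z/R)F$. Then there are $S_m\in H^0(M,L^m)$ with
$$\limsup_{m\to\infty}\|S_m-\sigma_m\|\le\delta(R),\qquad\text{where }\delta(R)\to0\text{ as }R\to\infty.$$
\end{proposition}
\begin{proof}
The form $dd^c\psi$ is degenerate outside $D$, so we first move some positivity there from inside $D$. Choose a smooth function $\eta_1$ on $\C$ with $\eta_1(\tau)=|\tau|^{-2}-\log|\tau|^2$ for $|\tau|\geq1$, and put
$$\eta(z)=\delta_0\,\eta_1(z_1+2)-\tfrac12\log(1+|z'|^2).$$
We have
$$dd^c\Psi_0=\one_{\{\xi<0\}}dd^c|z_1|^2+dd^c|z'|^2,$$
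and $\partial_\tau\partial_{\bar\tau}\eta_1=|\tau|^{-4}$ for $|\tau|\geq1$. So for a small fixed $\delta_0>0$,
\begin{equation}\label{barrier}
dd^c(\Psi_0+\eta)\geq c\,(1+|z|)^{-4}\,dd^c|z|^2 .
\end{equation}
Moreover $\eta\geq-C\log(2+|z|)$, and $\eta\to-\infty$ at infinity.

Put $A_R=1-\min_{|z|\le3R}\eta$, so that $A_R\le C\log(2+R)$. Choose $R'>3R$ such that $\eta+A_R\le-1$ near $\{|z|=R'\}$. By Corollary \ref{blowup}, the functions $\psi_m(z)=(m-m_0)\psi(z/\sqrt m)$ converge locally uniformly to $\Psi_0$. So for large $m$ the function $\Psi_0+\eta+A_R$ is greater than $\psi_m$ on $\{|z|\le3R\}$, and less than $\psi_m$ near $\{|z|=R'\}$.

We can therefore define a psh metric $\chi$ on $L^{m-m_0}$ by
$$\chi(z/\sqrt m)=\max\big(\psi_m(z),\,\Psi_0(z)+\eta(z)+A_R\big)\quad\text{for }|z|\le R',$$
and by $\chi=(m-m_0)\psi$ elsewhere. Since $\Psi_0\le|z|^2$ and $\eta$ is bounded above, $\chi\le(m-m_0)\phi+A_R+C$ for large $m$.

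On $\{|z|<3R\}$ we have $\chi(z/\sqrt m)=\Psi_0+\eta+A_R\geq\Psi_0$. By \eqref{barrier}, Lemma \ref{hormander} applies with $\Lambda=cmR^{-4}$. After rescaling, it gives
$$\|S_m-\sigma_m\|^2\le C\,e^{A_R}R^2\int_{R\le|z|\le2R}|F|^2e^{-\Psi_0}d\lambda$$
for large $m$, with $C$ independent of $R$. Since $e^{A_R}$ grows at most polynomially, the right-hand side tends to $0$ as $R\to\infty$ by Lemma \ref{fock} iii).
\end{proof}

We also need bounds that are uniform up to $\partial D$. Put $d(y)=\dist(y,M\setminus D)$. Here and below, distances are measured in $M_+$ and truncated at a small constant.

\begin{lemma}\label{bulk}
Let $E\subset M_+$ be compact. Then $b_m\le1+C/m$ on $E$, and
$$b_m\geq1-\frac Cm-Ce^{-cmd^2}\quad\text{on }E\cap D .$$
\end{lemma}
\begin{proof}
At $y\in E$, choose coordinates and a frame, uniformly in $y$, such that
$$\phi=|z|^2+O(|z|^4),\qquad dV=|a|^2\big(1+O(|z|^2)\big)\pi^{-n}d\lambda,$$
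where $a$ is the exponential of an affine holomorphic function. Then
$$b_m(y)=m^{-n}\sup_S\frac{|aS|^2(0)}{\|S\|^2}.$$
On $\{|z|<m^{-1/3}\}$ we have
$$e^{-m\phi}dV=|a|^2e^{-m|z|^2}\big(1+O(|z|^2+m|z|^4)\big)\pi^{-n}d\lambda .$$
The mean value inequality on spheres gives $\|S\|^2\geq|aS|^2(0)\,m^{-n}(1-C/m)$. This is the upper bound.

For the lower bound, let $r=\min(c\,d(y),m^{-1/3})$, with $c$ so small that $\{|z|<r\}\subset D$. We may assume $r\geq2m^{-1/2}$, since otherwise the claim is trivial. Put $\sigma=\kappa(2z/r)/a$. Then $\|\sigma\|^2\le m^{-n}(1+C/m)$.

Since $\psi=\phi$ on $\{|z|<r\}$, Lemma \ref{hormander} applies with $\chi=(m-m_0)\psi$ and $\Lambda=m-m_0$. It gives $S$ with $\|S-\sigma\|^2\le Cm^{-n}e^{-cmr^2}$. The difference $S-\sigma$ is holomorphic on $\{|z|<m^{-1/2}\}$, so $(aS)(0)=1+O(e^{-cmr^2})$. The lower bound follows.
\end{proof}

\section{Proof of Theorem \ref{main}}

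\begin{proof}[Proof of part i)]
For $|h|\le\e$, the set $(D+h)\setminus D$ lies in $D_\e\setminus D$, and $D\setminus(D+h)$ is a translate of $(D-h)\setminus D$. By Proposition \ref{mink}, the local $L^1$ distance between $\one_D$ and its translate by $h$ is $O(|h|)$. This means that $\one_D$ has locally bounded variation.

Now take a maximal $\e$-separated subset of $\partial D\cap E$. The balls of radius $\e/2$ about its points are disjoint. By Lemma \ref{porous}, each contains volume at least $c\e^{2n}$ of $D_{C\e}\setminus D$. By Proposition \ref{mink} there are at most $C\e^{1-2n}$ such points. The balls of radius $\e$ about them cover $\partial D\cap E$.
\end{proof}

\begin{proof}[Proof of part ii)]
We may assume $\varrho(x)=1$. Fix $\zeta\in\C^n$, and let $k_m=m^{-n/2}K_m(\cdot,\zeta/\sqrt m)$. Then $\widetilde k_m$ is the function on the left of \eqref{erfc}, and $\langle S,k_m\rangle=\widetilde S(\zeta)$ for every holomorphic $S$. By Lemma \ref{upper}, the norms $\|k_m\|$ are bounded, and
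$$|\widetilde k_m(z)|^2\le C\|k_m\|^2e^{m\psi(z/\sqrt m)} .$$

So any subsequence has a further subsequence along which $\widetilde k_m$ converges locally uniformly to an entire function $k$. We have $k\in\mathcal F$ by \eqref{scale}, and $|k|^2\le Ce^{\Psi_0}$ by Corollary \ref{blowup}. Hence $k\in\mathcal F_-$ by Lemma \ref{fock} ii).

Let $F\in\mathcal E$ and $R>|\zeta|+1$, and take $\sigma_m$ and $S_m$ as in Proposition \ref{approx}. The function $\widetilde S_m-\widetilde\sigma_m$ is holomorphic on $\{|z|<R\}$. By \eqref{scale} and the mean value inequality,
$$\widetilde S_m(\zeta)=F(\zeta)+O(\delta(R))+o(1).$$
On the other hand, along the subsequence,
$$\widetilde S_m(\zeta)=\langle S_m,k_m\rangle=\pi^{-n}\int\kappa(z/R)\,F\,\bar k\,e^{-|z|^2}d\lambda+O(\delta(R))+o(1).$$
Letting $m\to\infty$ and then $R\to\infty$, we obtain $F(\zeta)=\langle F,k\rangle$.

Since $\mathcal E$ is dense in $\mathcal F_-$, the function $k$ is the reproducing kernel of $\mathcal F_-$ at $\zeta$. Lemma \ref{fock} i) identifies the limit. The convergence is locally uniform in $(z,\zeta)$ by Lemma \ref{upper} and Montel's theorem.
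\end{proof}

In particular, at every regular point,
\begin{equation}\label{profile}
b_m(z/\sqrt m)\longrightarrow\beta(\xi):=\tfrac12\erfc(\sqrt2\,\xi)
\end{equation}
locally uniformly. The profile $\beta$ satisfies
\begin{equation}\label{const}
\int_{-\infty}^0(1-\beta)\,d\xi=\int_0^\infty\beta\,d\xi=\frac1{2\sqrt{2\pi}} .
\end{equation}

\begin{proof}[Proof of part iii)]
Let $f\geq0$ be continuous with compact support $E\subset M_+$, and put $\e=m^{-1/2}$. For $T\geq1$ with $T\e$ small, let
$$N_T=\{y\in E\cap D:d(y)\le T\e\},\qquad\rho=2T\e,\qquad p(y)=P(B(y,\rho)).$$

We first convert integrals over $N_T$ into integrals against $P$. For $y\in N_T$, Lemma \ref{porous} shows that a fixed fraction of $B(y,\rho)$ lies outside $D$. The relative isoperimetric inequality then gives
\begin{equation}\label{isop}
\vol(D\cap B(y,\rho))\le C\rho\,p(y).
\end{equation}
In particular $p>0$ almost everywhere on $N_T$. By Fubini's theorem, for bounded $u$,
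\begin{equation}\label{fubini}
\int_{N_T}u\,d\vol=\int J(x)\,dP(x),\qquad J(x)=\int_{N_T\cap B(x,\rho)}\frac{u}{p}\,d\vol .
\end{equation}
Cover $B(x,\rho)$ by a bounded number of sets $A$ of diameter less than $\rho$. On $A\cap N_T$, \eqref{isop} gives $\vol(D\cap A)\le C\rho\,p$. Hence
\begin{equation}\label{dom}
|J(x)|\le C\rho\sup|u| .
\end{equation}

Taking $u=1$, we find $\vol(N_T)\le CT\e$. Together with Lemma \ref{bulk}, this bounds the contribution from deep inside $D$:
\begin{equation}\label{tail}
\limsup_{m\to\infty}\frac1\e\int_{(E\cap D)\setminus N_T}|1-b_m|\,d\vol\le C\sum_{j\geq T-1}(j+1)e^{-cj^2}.
\end{equation}
The right-hand side tends to $0$ as $T\to\infty$.

Now fix $T$ and take $u=f\,(1-b_m)$. Let $x\in\partial^*D$, and write $y=\e z$ in the coordinates \eqref{regular}. Let $s(\xi)$ be the area of the intersection of a ball of radius $2T$ with a hyperplane at distance $|\xi|$ from its center. As $m\to\infty$ we have three limits:
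\begin{itemize}
\item $\e^{1-2n}p(\e z)\to s(\xi)$, uniformly for $|z|\le3T$ and $|\xi|\le3T/2$, by De Giorgi's theorem;
\item $d(\e z)/\e\to\max(-\xi,0)$, by Corollary \ref{blowup};
\item $u(\e z)\to f(x)(1-\beta(\xi))$, by \eqref{profile}.
\end{itemize}
The slice of $\{|z|<2T\}$ at height $\xi$ also has area $s(\xi)$. Therefore
$$\frac{J(x)}\e\longrightarrow f(x)\int_{\{|z|<2T,\ -T\le\xi\le0\}}\frac{1-\beta(\xi)}{s(\xi)}\,d\lambda=f(x)\int_{-T}^0(1-\beta)\,d\xi .$$
By \eqref{dom} we may apply dominated convergence in \eqref{fubini}. Letting $T\to\infty$ and using \eqref{tail} and \eqref{const}, we obtain \eqref{inner}.

Outside $D$, Fubini's theorem gives the inequality
$$\int_{M\setminus D}f\,b_m\,d\vol\geq\int\Big(\int_{B(x,\rho)\setminus D}\frac{f\,b_m}p\,d\vol\Big)dP(x),$$
where we omit the points at which $p=0$. The same rescaling, now with Fatou's lemma, yields
\begin{equation}\label{fatou}
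\liminf_{m\to\infty}\sqrt m\int_{M\setminus D}f\,b_m\,d\vol\geq\frac1{2\sqrt{2\pi}}\int f\,dP .
\end{equation}

Finally, suppose that $L$ is ample and $\omega>0$ on $D$. Then $D$ is a compact subset of $M_+$, and $\int_D\omega^n=c_1(L)^n$ by \eqref{ma}. By the Riemann-Roch theorem,
$$\int_MB_m\,dV=\dim H^0(M,L^m)=m^n\int_D\frac{\omega^n}{n!}+O(m^{n-1}).$$
So the mass outside $D$ equals the deficit inside $D$, up to $O(m^{n-1})$. By \eqref{inner},
$$m^{\frac12-n}\int_{M\setminus D}B_m\,dV=\frac{\sqrt m}{\pi^n}\int_D(1-b_m)\,d\vol+o(1)\longrightarrow\frac{P(M)}{2\sqrt{2\pi}\,\pi^n}.$$
By \eqref{fatou}, every weak limit of the left-hand side of \eqref{outer} is at least the right-hand side. The two measures have the same total mass, so they are equal.
\end{proof}

\begin{corollary}\label{rate}
If $L$ is ample and $\omega>0$ on $D$, then \eqref{tv} holds.
\end{corollary}
\begin{proof}
By Lemma \ref{bulk}, $|1-b_m|=1-b_m+O(1/m)$ on $D$. Now add the total masses in \eqref{inner} and \eqref{outer}, with the normalization $\omega^n/n!=\pi^{-n}d\vol$.
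\end{proof}

\begin{remark}
The proof of part ii) uses only that the rescaled droplets converge to a half-space along the chosen base points, and these may vary with $m$. So if $D$ is bounded by a $C^1$ hypersurface near a point of $M_+$, then \eqref{erfc} holds locally uniformly along this hypersurface.
\end{remark}

\section{Applications and examples}\label{secex}

The weights in the classical examples are infinite along a divisor. They reduce to the smooth case as follows.

\begin{proposition}\label{singular}
Let $Y\subset M$ be a divisor, and suppose that $\phi$ and $dV$ are smooth only on $M\setminus Y$. Assume that $\phi\to+\infty$ along $Y$, and that $e^{-m_1\phi}dV$ is locally bounded near $Y$ for some $m_1$. Then Theorem \ref{main} and \eqref{tv} remain true, with $M_+\setminus Y$ in place of $M_+$.
\end{proposition}
\begin{proof}
The envelope $\psi$ is psh on $M$, so there is a smooth metric $\phi_1\geq\psi+4$. Let $\phi'$ be a smooth regularized minimum of $\phi$ and $\phi_1$, with
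$$\min(\phi,\phi_1)-1\le\phi'\le\min(\phi,\phi_1)$$
and with $\phi'=\phi$ outside the neighborhood $N=\{\phi>\phi_1-2\}$ of $Y$. Then $\psi\le\phi'\le\phi$, and $\phi'\geq\psi+1$ on $N$. So $\phi'$ has the same envelope and the same droplet as $\phi$.

Choose a smooth volume form $dV'$ equal to $dV$ outside $N$, and let $\|\cdot\|'$ be the norm defined by $\phi'$ and $dV'$. For $m\geq m_1$ we have $e^{-m\phi}dV\le Ce^{-m\phi'}dV'$ on $N$. By Lemma \ref{upper}, the contribution of $N$ to either squared norm of a holomorphic section $S$ is $O(m^ne^{-m})\|S\|'^2$.

The two inner products on $H^0(M,L^m)$ thus agree up to an exponentially small relative error. The same then holds for their reproducing kernels, and both Bergman measures give exponentially small mass to $N$.
\end{proof}

\begin{corollary}
Let $Q$ be a smooth function on $\C^n$ with $Q\geq(1+\delta)\log(1+|z|^2)-C$ for some $\delta>0$. Let $K_m$ be the reproducing kernel of the polynomials of degree at most $m$ in $L^2(e^{-mQ}d\lambda)$. Then the droplet has locally finite perimeter in $\{dd^cQ>0\}$, and \eqref{erfc} and \eqref{inner} hold there. If $Q$ is strictly psh near the droplet, then \eqref{outer} and \eqref{tv} hold as well.
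\end{corollary}
\begin{proof}
Apply Proposition \ref{singular} to $\mathcal O(1)$ on $\C P^n$, with $Y$ the hyperplane at infinity.
\end{proof}

\begin{corollary}
Suppose $\omega>0$ on $M$. Let $Y$ be a divisor and $a>0$ a rational number such that $L-aY$ is big. For $am\in\mathbb Z$, let $K_m$ be the reproducing kernel of the sections of $L^m$ that vanish to order at least $am$ along $Y$. Let $D$ be the set where $\phi$ agrees with the largest psh metric below $\phi$ whose curvature dominates $a[Y]$.

Then parts i) and ii) of Theorem \ref{main}, and \eqref{inner}, hold outside $Y\cup\mathbb B_+(L-aY)$. If $L-aY$ is ample, then \eqref{outer} and \eqref{tv} hold as well.
\end{corollary}
\begin{proof}
Write $a=p/q$ in lowest terms, and let $s_Y$ be the canonical section of $\mathcal O(Y)$. Division by $s_Y^{am}$ identifies our sections with those of $(L^q\otimes\mathcal O(-pY))^{m/q}$. This is an isometry for the weight $q\phi-p\log|s_Y|^2$, whose curvature off $Y$ is $q\omega$. Now apply Proposition \ref{singular}, and rescale the coordinates by $\sqrt q$.
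\end{proof}

\begin{example}
Let us check the constant. For $Q=|z|^2$ on $\C^n$, the droplet is the unit ball, with perimeter $2\pi^n/(n-1)!$. So \eqref{outer} predicts that the mass outside the ball is asymptotic to
$$\frac{m^{n-1/2}}{\sqrt{2\pi}\,(n-1)!}.$$

This can be computed directly. There are asymptotically $m^{n-1}/(n-1)!$ monomials of degree $k=m-t\sqrt m$. For each of them, normalized, $m|z|^2$ has a Gamma distribution with parameter $k+n$. Its mass outside the ball therefore tends to $\frac12\erfc(t/\sqrt2)$. Since $\int_0^\infty\frac12\erfc(t/\sqrt2)\,dt=1/\sqrt{2\pi}$, summing over $k\le m$ gives the same value.
\end{example}

\begin{example}\label{corner}
On a product $M_1\times M_2$ with weight $\phi_1+\phi_2$, the Bergman kernel is the product of the two kernels and the droplet is $D_1\times D_2$. If $x_1$ and $x_2$ are regular points, then the droplet has density $1/4$ at $(x_1,x_2)$, and the limit kernel there is a product of two error function kernels.

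So in higher dimensions the boundary of the droplet can have corners even for real analytic weights, and \eqref{erfc} need not hold at every boundary point. By Theorem \ref{main}, the points where it fails carry no perimeter.
\end{example}

\begin{thebibliography}{99}

\bibitem{AH} S. Alexakis and K. Hirachi, {\it Integral K\"ahler invariants and the Bergman kernel asymptotics for line bundles}, Adv. Math. {\bf 308} (2017).

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, {\it Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{AKM} Y. Ameur, N.-G. Kang and N. Makarov, {\it Rescaling Ward identities in the random normal matrix model}, Constr. Approx. {\bf 50} (2019).

\bibitem{BK} E. Bedford and M. Kalka, {\it Foliations and complex Monge-Amp\`ere equations}, Comm. Pure Appl. Math. {\bf 30} (1977).

\bibitem{BT} E. Bedford and B. A. Taylor, {\it A new capacity for plurisubharmonic functions}, Acta Math. {\bf 149} (1982).

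\bibitem{Ber} R. Berman, {\it Bergman kernels and equilibrium measures for line bundles over projective manifolds}, Amer. J. Math. {\bf 131} (2009).

\bibitem{Caf} L. Caffarelli, {\it The obstacle problem revisited}, J. Fourier Anal. Appl. {\bf 4} (1998).

\bibitem{Cat} D. Catlin, {\it The Bergman kernel and a theorem of Tian}, in: Analysis and geometry in several complex variables, Birkh\"auser, 1999.

\bibitem{CW} J. Cronvall and A. Wennman, {\it A direct approach to soft and hard edge universality for random normal matrices}, preprint, 2025.

\bibitem{Dem} J.-P. Demailly, {\it Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. {\bf 15} (1982).

\bibitem{FH} P. Forrester and G. Honner, {\it Exact statistical properties of the zeros of complex random polynomials}, J. Phys. A {\bf 32} (1999).

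\bibitem{HW} H. Hedenmalm and A. Wennman, {\it Planar orthogonal polynomials and boundary universality in the random normal matrix model}, Acta Math. {\bf 227} (2021).

\bibitem{Lu} Z. Lu, {\it On the lower order terms of the asymptotic expansion of Tian-Yau-Zelditch}, Amer. J. Math. {\bf 122} (2000).

\bibitem{Mo1} L. Molag, {\it Edge behavior of higher complex-dimensional determinantal point processes}, Ann. Henri Poincar\'e {\bf 24} (2023).

\bibitem{Mo2} L. Molag, {\it A pluricomplex error-function kernel at the edge of polynomial Bergman kernels}, preprint, 2026.

\bibitem{PS} F. Pokorny and M. Singer, {\it Toric partial density functions and stability of toric varieties}, Math. Ann. {\bf 358} (2014).

\bibitem{RS} J. Ross and M. Singer, {\it Asymptotics of partial density functions for divisors}, J. Geom. Anal. {\bf 27} (2017).

\bibitem{Tia} G. Tian, {\it On a set of polarized K\"ahler metrics on algebraic manifolds}, J. Differential Geom. {\bf 32} (1990).

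\bibitem{Xu} H. Xu, {\it A closed formula for the asymptotic expansion of the Bergman kernel}, Comm. Math. Phys. {\bf 314} (2012).

\bibitem{Zel} S. Zelditch, {\it Szeg\H o kernels and a theorem of Tian}, Internat. Math. Res. Notices (1998).

\bibitem{ZZ} S. Zelditch and P. Zhou, {\it Interface asymptotics of partial Bergman kernels on $S^1$-symmetric K\"ahler manifolds}, J. Symplectic Geom. {\bf 17} (2019).

\end{thebibliography}

\end{document}
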